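# The tempered fundamental group determines a hyperbolic curve over $\mathbb C_p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isomorphism between the geometric tempered fundamental groups of two hyperbolic curves over $\mathbb C_p$ comes from a unique continuous semilinear isomorphism of the curves. No Galois action is assumed. The result extends to all complete algebraically closed extensions of $\mathbb Q_p$. In particular
$$\operatorname{Out}\pi_1^{\rm temp}(\mathbb P^1_{\mathbb C_p}\setminus\{0,1,\infty\})=G_{\mathbb Q_p}\times S_3,$$
and André's $p$-adic Grothendieck–Teichmüller group equals $G_{\mathbb Q_p}$.

## 1. Introduction

Fix a prime $p$ and put $T=\mathbb P^1_{\mathbb C_p}\setminus\{0,1,\infty\}$. André's main theorem [A, 7.2.1] says that
$$G_{\mathbb Q}\cap\overline{\operatorname{Out}}\,\pi_1^{\rm temp}(T)=G_{\mathbb Q_p}\qquad\text{in }\operatorname{Out}\pi_1^{\rm alg}(T),$$
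where the bar denotes closure. He defined local Grothendieck–Teichmüller groups $GT_p\subset\widehat{GT}_p$ and deduced that $G_{\mathbb Q}\cap\widehat{GT}_p=G_{\mathbb Q_p}$. These statements concern automorphisms already known to be Galois. We determine all automorphisms.

### Previous results

The strongest results known to me are the following.

* Mochizuki recovered the dual graph of the stable reduction from the tempered group [M2, Cor. 3.11]. Lepage recovered its metric for Mumford curves [L1].
* Lepage recovered the Berkovich topological space of a curve satisfying resolution of nonsingularities, and proved that property for Mumford curves over $\overline{\mathbb Q}_p$ [L2, L3]. Mochizuki and Tsujimura proved it for all hyperbolic curves over $\overline{\mathbb Q}_p$. They also showed that the various $p$-adic versions of $\widehat{GT}$ coincide [MT].
* The tempered group determines the isomorphism class, up to Galois conjugation, of a once-punctured Tate curve over $\overline{\mathbb Q}_p$ (Lepage [L2]) and of a hyperbolic curve of genus zero over $\overline{\mathbb Q}_p$ (Tsujimura [T2]).
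* Hoshi and Mochizuki proved a version of André's theorem for arbitrary hyperbolic curves [HM2]. Tsujimura constructed a retraction of the $p$-adic Grothendieck–Teichmüller group onto $G_{\mathbb Q_p}$ [T1].

These results do not show that a given isomorphism of tempered groups is geometric, even for $T$.

### New results

A *base field* is a complete algebraically closed valued extension $C$ of $\mathbb Q_p$, with $|p|=1/p$. Call a hyperbolic curve over $C$ *minimal* if it has no model over a proper complete algebraically closed subfield. **Every hyperbolic curve over $\mathbb C_p$ is minimal.**

For curves $X_i/C_i$, let $\operatorname{Isom}(X_1,X_2)$ be the set of pairs $(\sigma,f)$, where $\sigma:C_1\to C_2$ is an isometric field isomorphism and $f:X_1^\sigma=X_1\otimes_{\sigma}C_2\to X_2$ is a $C_2$-isomorphism.

**Theorem A.** *Let $X_1/C_1$ and $X_2/C_2$ be minimal hyperbolic curves, proper or affine. The natural map*
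$$\operatorname{Isom}(X_1,X_2)\longrightarrow\operatorname{Isom}\big(\pi_1^{\rm temp}(X_1),\pi_1^{\rm temp}(X_2)\big)/\operatorname{Inn}$$
*is bijective. On the right, isomorphisms are those of topological groups.*

Minimality loses nothing. Every hyperbolic curve has a minimal model, over the completed algebraic closure of its field of moduli. The tempered group is invariant under extension of base fields [L1, §3]. So Theorem A describes all isomorphisms between tempered groups of hyperbolic curves over arbitrary base fields.

**Corollary B.**

1. *For every hyperbolic curve $X/\mathbb C_p$ there is an exact sequence*
$$1\to\operatorname{Aut}_{\mathbb C_p}(X)\to\operatorname{Out}\pi_1^{\rm temp}(X)\to\{\sigma\in G_{\mathbb Q_p}:X^\sigma\cong X\}\to1.$$
2. $\operatorname{Out}\pi_1^{\rm temp}(T)=\overline{\operatorname{Out}}\,\pi_1^{\rm temp}(T)=G_{\mathbb Q_p}\times S_3$.
3. *In the notation of [A, §8.6], $GT_p=\widehat{GT}_p=GT_p^{(4)}=G_{\mathbb Q_p}$.*

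André observed that $GT_p=G_{\mathbb Q_p}$ would follow from $\widehat{GT}=G_{\mathbb Q}$ [A, 8.7.2]. Here it is unconditional, and the pentagon relation is not used. We make no claim about $\widehat{GT}$ itself, on which Mochizuki and Tsujimura have reported work in progress [M3].

The main geometric ingredient is the following theorem.

**Theorem C.** *Let $X/C$ be a minimal proper curve of genus at least $2$, and $U\subset X^{\rm an}$ a connected affinoid domain. Let $f$ be a rational function with no zero or pole on $U$, and let $m\ge1$. There are a connected finite étale cover $Y\to X$, a section $s:U\to Y^{\rm an}$, and a $\mu_m$-torsor on $Y$ whose pullback by $s$ is the torsor of $m$-th roots of $f$.*

Section 3 proves Theorem C. Section 4 uses it to recover discs, and their entire first $p$-adic cohomology, from the tempered group. Section 5 shows that these cohomology groups determine the base field and the values of differential forms. Section 6 recovers the curve.

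Several ideas come from earlier work. The link between zeros of Hodge–Tate forms, splitting radii of $\mu_{p^n}$-torsors and stable reduction is Lepage's [L2]. The use of compact subgroups, and of canonical embeddings obtained from Hodge–Tate theory, is Mochizuki's [M1, M2]. Covers with a sheet over the exterior of prescribed discs are constructed over $\overline{\mathbb Q}_p$ in [O]. We construct the covers we need directly, and use neither [O] nor [MT].

## 2. Standard facts

Curves are identified with their Berkovich analytifications. The smooth compactification of $X$ is $\overline X$. A *cover* is a connected finite étale cover. Radii of discs lie in $|C^\times|$, and $\|\cdot\|_E$ is the supremum norm on $E$.

We fix compatible roots of unity in each base field and identify $\mu_m$ with $\mathbb Z/m$. The group $H^1(U,\mathbb Z/m)$ classifies finite étale torsors, and $H^1(U,\mathbb Z_p)=\varprojlim H^1(U,\mathbb Z/p^n)$. The Kummer classes of a unit $u$ in these groups are written $\kappa_m(u)$ and $\kappa(u)$.

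**(F1) Curves** ([B, Ch. 3–4], [BPR], [FM], [R, §3.5]). A skeleton of a smooth proper curve is the finite graph attached to a semistable model. Its complement is a disjoint union of open discs. A *disc in the curve* means a subdisc of one of these, for some skeleton.

Let $\mathbb H(X)$ be the set of points of type 2 or 3. These are exactly the interior points of arcs, and the points of type 2 are the branch points. Every arc with endpoints in $\mathbb H(X)$ lies in a skeleton. Connected analytic domains are arcwise connected. Open sets with finite boundary form a basis of the topology. A finite étale map that splits at a point splits near that point.

Compact separated smooth analytic curves without boundary are algebraic, as are finite morphisms between them. For an affinoid domain $U$, the rational functions without poles on $U$ are dense in $\mathcal O(U)$ (Runge's theorem).

**(F2) Discs.** Let $E=\{|z-y|\le r\}$. Then $H^1(E,\mathbb Z/m)=\mathcal O(E)^\times/m$. Each unit $u$ is a constant times $1+g$, with $g(y)=0$ and $\|g\|_E<1$. In particular $|u|$ is constant and $\|u'/u\|_E\le1/r$. The unit $1+g$ is an $m$-th power if $p\nmid m$ or if $\|g\|_E\le p^{-2}|m|$. Consequently:

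* if $p\nmid m$, every $\mathbb Z/m$-torsor on an open or closed disc is trivial;
* every $\mathbb Z/m$-torsor on $E$ is trivial on each subdisc of radius at most $p^{-2}|m|r$.

Represent $c\in H^1(E,\mathbb Z_p)$ by units $u_n$ with $u_{n+1}=u_nb_n^{p^n}$ and $u_n(y)=b_n(y)=1$. Put
$$\omega_c=\lim_n du_n/u_n .$$
This is independent of the choices and additive in $c$, and $\|\omega_c/dz\|_E\le1/r$. On a smaller closed disc about $y$, the norms $\|b_n-1\|$ are bounded by a constant less than $1$. There the $u_n$ converge to a unit $u$ with $c=\kappa(u)$ and $\omega_c=du/u$.

**(F3) Hodge–Tate forms** ([S, Thm. 3.20 and Lemma 3.24]; see also [L3, §1]). For a smooth proper curve $X/C$ there is a functorial $\mathbb Z_p$-linear map
$$H^1(X,\mathbb Z_p)\to H^0(X,\Omega^1),\qquad c\mapsto\omega_c .$$
It restricts on closed discs to the map of (F2), and its image spans $H^0(X,\Omega^1)$ over $C$.

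**(F4) Tempered groups** ([A, §4.5], [L1, §1.1]). Let $Y_n\to X$ be a cofinal tower of Galois covers, with groups $G_n$. Let $\Delta_n$ be the Galois group over $X$ of the universal topological cover of $Y_n$. It is an extension of $G_n$ by the finitely generated free group $F_n=\pi_1^{\rm top}(Y_n)=\pi_1^{\rm top}(\overline Y_n)$. One has $\pi_1^{\rm temp}(X)=\varprojlim\Delta_n$, with surjective transition maps. This group embeds in its profinite completion $\pi_1^{\rm alg}(X)=\varprojlim G_n$.

## 3. Realizing local torsors on global covers

In this section $X/C$ is proper of genus at least $2$. A class $c\in H^1(U,\mathbb Z/m)$ on a connected affinoid $U\subset X$ is *realizable* if $c=s^*c'$ for some cover $Y\to X$, section $s:U\to Y$ and class $c'\in H^1(Y,\mathbb Z/m)$.

Call $y\in X(C)$ *accessible* if, for every closed disc $D\ni y$, some cover of $X$ of degree greater than $1$ has a section over $X\setminus D$. Let $Z$ be the set of accessible points. It is closed in $X(C)$, because each $D(C)$ is open.

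We first show that ramification at accessible points can be removed.

**Lemma 3.1.** *Let $S\subset Z$ be finite, and let $c\in H^1(X\setminus S,\mathbb Z/m)$ be the class of an algebraic torsor. The restriction of $c$ to any connected affinoid $U\subset X\setminus S$ is realizable.*

*Proof.* We may assume $S=\{y_1,\dots,y_k\}$ is nonempty. Choose disjoint open discs $B_i=\{|z_i|<1\}$ centred at the $y_i$ and disjoint from $U$. Put $\rho=p^{-3}|m|$ and choose $\varepsilon\in|C^\times|$ with $\varepsilon<\rho^2$. Set
$$D_i=\{|z_i|\le\varepsilon\},\quad A_i=B_i\setminus D_i,\quad W=X\setminus\bigcup D_i,\quad W_0=X\setminus\bigcup B_i .$$

*Step 1. There is a cover $Y\to X$ with a section $s$ over $W$ such that $L=Y\setminus s(W_0)$ is connected.*

Choose covers $Y_i$ of degree greater than $1$ with sections $s_i$ over $X\setminus D_i$. Let $Y'$ be the component of their fibre product containing the image of $s'=(s_1,\dots,s_k)|_W$. The section $s'$ does not extend over any $B_i$. Otherwise $s_i$ would extend to all of $X$.

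Put $L'=Y'\setminus s'(W_0)$, and let $J$ be a component of $L'$. Since $Y'$ is connected, $J$ contains some $s'(A_i)$. It therefore contains the component of the preimage of $B_i$ that contains $s'(A_i)$. That component has degree greater than $1$ over $B_i$, so it has a point over $A_i$ outside $s'(W)$. Hence $J$ contains a whole component $W'\ne s'(W)$ of the preimage of $W$.

Choose a prime $\ell>\max(p,\deg(Y'/X))$ and a nontrivial $\mathbb Z/\ell$-torsor $P$ on $X$. It is trivial on each $B_i$. It is nontrivial on $W$, since otherwise the trivializations could be matched along the connected sets $A_i$. As $\deg(W'/W)<\ell$, it remains nontrivial on $W'$. Its pullback $P_J$ to each $J$ is therefore connected.

Glue the pullback of $P$ to $L'$ with the trivial torsor on $s'(W)$, along the annuli $s'(A_i)$. This gives a torsor $Y\to Y'$ containing $\ell$ copies of $W$. Each copy meets each $P_J$. Let $s(W)$ be one copy. Then $Y\setminus s(W_0)$ is the union of the $P_J$ and the other $\ell-1$ copies. It is connected, and so is $Y$.

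*Step 2. Extension of the torsor.*

Glue the discs $\{|z_i|>\varepsilon\}\subset\mathbb P^1$ to $L$ along $s(A_i)\cong A_i$. This caps off the ends of $L$ and gives a connected smooth proper curve $L^+$. Let $\infty_i\in L^+$ be the point $z_i=\infty$.

Let $a_i\in\mathbb Z/m$ be the residue of $c$ at $y_i$, so that $\sum a_i=0$. Since $L^+$ is connected, there is an algebraic class $c^+$ on $L^+\setminus\{\infty_1,\dots,\infty_k\}$ with residues $-a_i$.

The class $c-a_i\kappa_m(z_i)$ extends over $B_i$, so by (F2) it vanishes on $|z_i|<\rho$. Likewise $c^+-a_i\kappa_m(z_i)$ extends over the disc $|z_i|>\varepsilon$ and vanishes on $|z_i|>\varepsilon/\rho$. Thus $c$ and $c^+$ agree on the nonempty annulus $A_i'=\{\varepsilon/\rho<|z_i|<\rho\}$.

The open sets
$$s\Big(X\setminus\bigcup\{|z_i|\le\varepsilon/\rho\}\Big)\qquad\text{and}\qquad L\setminus\bigcup s(\{\rho\le|z_i|<1\})$$
cover $Y$, and their intersection is $\bigsqcup s(A_i')$. Glue the torsor $c$ on the first to the torsor $c^+$ on the second. The resulting class $c'$ satisfies $s^*c'=c$ on $W_0\supset U$. ∎

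**Lemma 3.2.** *Let $B\subset X$ be an open disc and $Y\to X$ a cover. Suppose that a component $Q$ of the preimage of $B$ is not isomorphic to an open disc. Then some cover of degree greater than $1$ has a section over $X\setminus B$.*

*Proof.* It suffices to find a cover in which the preimage of $X\setminus B$ is disconnected. Indeed, its Galois closure has the same property, and the quotient of that closure by the stabilizer of one component is the required cover.

We may thus assume that the preimage of $X\setminus B$ in $Y$ is connected. Then $Y\setminus Q$ is connected. The set $Q$ is a component of the complement of finitely many points of type 2. It therefore has finitely many ends, each represented by an open annulus.

If $Q$ has at least two ends, removing a short annulus at one end does not disconnect $Y$. Cutting along its skeleton gives a connected topological double cover of $Y$ that is trivial outside $Q$.

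If $Q$ has one end, cap it with a disc to get a proper curve $Q^+$. Its genus is positive, since the complement of a closed disc in $\mathbb P^1$ is an open disc. A nontrivial $\mathbb Z/\ell$-torsor on $Q^+$, with $\ell\ne p$ prime, is trivial on the added open disc and hence nontrivial on $Q$. Being trivial on the end annulus, it extends to a connected torsor on $Y$ that is trivial outside $Q$.

In both cases the preimage of $X\setminus B$ in the new cover is disconnected. ∎

**Lemma 3.3.** *Let $S\subset Z$ be finite, and let $c\in H^1(X\setminus S,\mathbb Z_p)$ be a system of algebraic torsors. Every isolated zero $y\in X(C)\setminus S$ of $\omega_c$ is accessible.*

*Proof.* Near $y$ we have $c=\kappa(f)$, where $f-1$ vanishes to finite order $e\ge2$. In a suitable coordinate on an arbitrarily small open disc $B=\{|z|<1\}$ about $y$, we can write $f=1+az^e$ with $0<|a|<1$.

Let $Q$ be the component of the Kummer cover $u^{p^n}=1+az^e$ of $B$ containing the point $q=(z,u)=(0,1)$. By Lemma 3.1, $Q$ is a component of the preimage of $B$ in some cover of $X$. By Lemma 3.2, it suffices to show that $Q$ is not an open disc for large $n$.

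Suppose that $Q=\{|w|<1\}$ with $w(q)=0$. Since $Q\to B$ is étale, $z'=dz/dw$ has constant absolute value $\lambda$. We have $|u|=1$, $|u'|\le1$ and
$$p^n\,u'/u=ea\,z^{e-1}z'/(1+az^e).$$
Letting $|z|\to1$ gives $\lambda\le|p^n|/|ea|$. In particular $\lambda<1$ for large $n$.

The function $u-1$ vanishes only at $q$, with leading term $p^{-n}a\,z'(0)^ew^e$. So $(u-1)/w^e$ has constant absolute value, and on $Q$
$$|u-1|\le|p^{-n}a|\,\lambda^e\le|a|\,|ea|^{-e}\,|p^n|^{e-1}.$$
For large $n$ this is less than $|p|^{1/(p-1)}$. Then $u$ takes no nontrivial $p$-power root of unity as a value, so $q$ is the only point over $z=0$. Hence $Q\to B$ is an isomorphism of open unit discs. This gives $\lambda=1$, a contradiction. ∎

**Proposition 3.4.** *If $X$ is minimal, then $Z=X(C)$.*

*Proof.* Let $\mathcal G\subset C(X)^\times$ be the group of functions whose zeros and poles lie in $Z$. Let $\mathcal L$ be the $\mathbb Q$-span of the forms $\omega_c$, for $c\in H^1(X,\mathbb Z_p)$, and $df/f$, for $f\in\mathcal G$. Each element of $\mathcal L$ has a positive integer multiple of the form $\omega_{c+\kappa(f)}$. By Lemma 3.3, the zeros and poles of a nonzero element of $\mathcal L$ lie in $Z$.

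Let $\mathcal E$ be the $\mathbb Q$-space of rational forms that, on every closed disc disjoint from $Z$, are uniform limits of elements of $\mathcal L$. Every point of $X(C)\setminus Z$ lies in such a disc. A nonzero uniform limit of units on a closed disc is a unit. So the zeros and poles of nonzero elements of $\mathcal E$ also lie in $Z$.

Fix a nonzero form $\theta=\omega_{c_0}$ with $c_0\in H^1(X,\mathbb Z_p)$, and put
$$\mathcal N=\{\omega/\theta:\omega\in\mathcal E\}.$$
This $\mathbb Q$-space contains $1$, and its nonzero elements lie in $\mathcal G$. Let $R\subset C(X)$ be the ring generated by $\mathcal N$, and $K$ its fraction field.

*We claim that $dR\subset\mathcal E$.* By polarization, $R$ is spanned over $\mathbb Q$ by the powers $f^k$ with $f\in\mathcal N$. For nonconstant $f\in\mathcal N$ we have $1-p^nf\in\mathcal G$. On every closed disc disjoint from $Z$,
$$f^{k-1}df=\lim_{n\to\infty}p^{-nk}\Big(-d\log(1-p^nf)-\sum_{j=1}^{k-1}p^{nj}f^{j-1}df\Big).$$
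The claim follows by induction on $k$.

An element $r\in R$ has no poles outside $Z$. If it is nonconstant, then $2r\,dr$ is a nonzero element of $\mathcal E$, so $r$ has no zeros outside $Z$ either. Hence
$$K^\times\subset\mathcal G.\tag{3.1}$$

By the claim, the derivation $\partial=d/\theta$ of $C(X)$ preserves $K$. Its field of constants in $K$ is $F=K\cap C$. Linear dependence over the constants is detected by the Wronskian, so $K$ and $C$ are linearly disjoint over $F$.

By (F3), the compositum $KC$ contains all ratios of regular forms. If $X$ is not hyperelliptic, this gives $KC=C(X)$. If $X$ is hyperelliptic, $KC$ contains the subfield fixed by the hyperelliptic involution. It also contains $\partial t$ for a nonconstant ratio $t=\omega_c/\theta$, and the involution changes the sign of $\partial t\neq0$. So again $KC=C(X)$.

Choose a finitely generated extension $K_0/F$ inside $K$ with $K_0C=C(X)$. By linear disjointness, $K_0$ is the function field of a model of $X$ over $F$. Minimality now implies that the algebraic closure $\overline F$ is dense in $C$.

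Take a nonconstant $t\in K$. Applying (3.1) to $P(t)$, for $0\ne P\in F[x]$, gives $t^{-1}(\overline F)\subset Z$. This set is dense in $X(C)$, and $Z$ is closed. ∎

*Proof of Theorem C.* By Proposition 3.4, Lemma 3.1 applies to $\kappa_m(f)$, with $S$ the support of the divisor of $f$. ∎

**Corollary 3.5.** *Let $X$ be minimal.*

1. *Every $\mathbb Z/m$-torsor on a closed disc in $X$ is realizable.*
2. *Some cover $Y$ of $X$ has $\pi_1^{\rm top}(Y)$ of rank at least $2$.*

*Proof.* Part 1 follows from Theorem C, (F2) and Runge's theorem. For part 2, apply Step 1 of Lemma 3.1 with three points. Then $Y$ is the union of two connected open sets whose intersection has three components. ∎

## 4. Recovering points and discs

Now let $X$ be any hyperbolic curve, and put $\Pi=\pi_1^{\rm alg}(X)$. This group acts on the compact Hausdorff space
$$\widehat X=\varprojlim\overline Y,$$
where $Y$ runs over the pointed covers of $X$. If an open subgroup $H$ corresponds to $Y$, then $\widehat X/H=\overline Y$. The stabilizer $H_x$ of $x\in\widehat X$ is its decomposition group. It is trivial over $Y(C)$ and isomorphic to $\widehat{\mathbb Z}$ over a cusp. Over a point of type 4 it is pro-$p$, because there the residue field is algebraically closed and the value group is divisible.

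Call a subgroup of $\Pi$ *elliptic* if it fixes a point of $\widehat X$.

**Lemma 4.1.** *A subgroup of $\Pi$ is elliptic if and only if it lies in a $\Pi$-conjugate of a compact subgroup of $\pi_1^{\rm temp}(X)$.*

*Proof.* Use the notation of (F4), and let $\overline Y_n^\infty$ be the universal topological cover of $\overline Y_n$. A compact subgroup has finite image in $\Delta_n$. This image fixes a point of the tree in $\overline Y_n^\infty$ lying over a $G_n$-stable skeleton. So the subgroup has a nonempty compact fixed set in every $\overline Y_n$, and hence in $\widehat X$.

Conversely, lift a point of $\overline X$ to compatible points $x_n\in\overline Y_n^\infty$. They define a point $x\in\widehat X$. The stabilizer of $x_n$ in $\Delta_n$ maps isomorphically onto the stabilizer of its image in $G_n$. The inverse limit of these stabilizers is a compact subgroup with image $\Pi_x$. Finally, $\Pi$ is transitive on each fibre of $\widehat X\to\overline X$. ∎

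Call $X$ *good* if $\overline X$ is minimal, of genus at least $3$, and not hyperelliptic.

**Lemma 4.2.** *Every minimal hyperbolic curve has a good cover. Every cover of a good curve is good.*

*Proof.* Choose a Galois cover $Y\to X$, ramified over every cusp, with $\overline Y$ of genus at least $2$. If $\overline Y$ descends to an algebraically closed subfield, so do its automorphisms, the quotient $\overline X$ and the branch locus. Thus $\overline Y$ is minimal if $X$ is.

A proper curve dominating a minimal proper curve of genus at least $2$ is minimal. Indeed, suppose the first descends to an algebraically closed subfield $F$. By the de Franchis–Severi theorem, the moduli point of the second has finite orbit under $\operatorname{Aut}(C/F)$. So the second descends too.

An étale cyclic triple cover of $\overline Y$ is not hyperelliptic, since an automorphism of order $3$ of a hyperelliptic curve has a fixed point. This gives a good cover. Finally, a hyperelliptic curve cannot dominate a non-hyperelliptic curve of genus at least $3$, as one sees by pulling back ratios of regular forms. ∎

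For open subgroups $N\triangleleft H$ of $\Pi$, put
$$\widehat\Sigma(H,N)=\{x\in\widehat X:H_x\not\subset N\},$$
and let $\Sigma(H,N)$ be its image in $\widehat X/H$. Both sets are compact. They grow as $N$ shrinks.

**Lemma 4.3.** *Let $X$ be good and $H\subset\Pi$ open. Every skeleton of $\overline Y=\widehat X/H$ lies in some $\Sigma(H,N)$.*

*Proof.* By compactness, it suffices to treat a short segment $I$ of the skeleton issuing from a given point in a given direction. For $I$ short enough, there is a rational function $f$ such that $\log|f|$ has constant nonzero slope on $I$. Choose a prime $\ell$ not dividing this slope. Then $f$ is not an $\ell$-th power near any point of $I$, so $\kappa_\ell(f)$ splits at no point of $I$.

By Theorem C, this class is realizable on a connected affinoid containing $I$. A Galois closure of the resulting torsor gives the required $N$. ∎

The next statement is an analogue of F. K. Schmidt's theorem on independent valuations.

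**Proposition 4.4.** *If $X$ is good, each $g\ne1$ in $\Pi$ fixes at most one point of $\widehat X$.*

*Proof.* Replacing $g$ by a nontrivial element of the closed subgroup it generates, we may assume that this subgroup is pro-$q$ for a prime $q$. Let $F$ be the fixed set of $g$.

For an open normal subgroup $N\not\ni g$, put $H=\langle g\rangle N$ and $\overline Y=\widehat X/H$. Let $\chi:H\to\mathbb Z/q$ be the character with $\chi(N)=0$ and $\chi(g)=1$. Since $H/N$ is a cyclic $q$-group,
$$F_N:=\{x:gx\in Nx\}=\{x:\chi(H_x)\ne0\}.$$
The compact sets $F_N$ decrease to $F$ as $N$ shrinks.

*The set $F$ is connected.* Suppose $F=F'\sqcup F''$, with both parts closed and nonempty. Choose disjoint open neighbourhoods of the two parts, pulled back from a finite level. For small $N$ they are $N$-stable and cover $F_N$. On $F_N$, the $H$-orbits are $N$-orbits. So the locus in $\overline Y$ where $\chi$ does not split is a disjoint union of closed sets $\Sigma'$ and $\Sigma''$, containing the images of $F'$ and $F''$ respectively.

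Choose an open set $V\supset\Sigma'$ with finite boundary and with closure disjoint from $\Sigma''$. The finite $\mathbb Z/q$-covering of $\overline Y$ defined by $\chi$ is trivial near $\partial V$. Glue its restriction over $V$ to the trivial covering outside $V$. The result is étale over $Y$, so it defines a character $\chi'$ of $H$.

For $x\in F'$ we have $\chi'=\chi$ on $H_x$, so $\chi'(g)=1$. For $x\in F''$ we have $\chi'=0$ on $H_x$, so $\chi'(g)=0$. This is a contradiction.

*The set $F$ has at most one point.* Otherwise choose $N$ so that the image of $F$ in $\overline Y$ has more than one point. Being connected, this image is infinite. Pick $x\in F$ whose image $\bar x$ is not a cusp. Choose a closed neighbourhood $M$ of $\bar x$ that contains no cusp and does not contain the whole image of $F$.

Let $F_0$ be the component of $x$ in the part of $F$ over $M$. In a connected compact Hausdorff space, each component of a proper closed subset meets the boundary of that subset. So $F_0$ contains a point $x'$ with image $\bar x'\ne\bar x$. The image of $F_0$ is compact. It contains no $C$-point, because stabilizers over $Y(C)$ are trivial.

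Write $\chi=\kappa_q(f_0)$ on the function field of $Y$. By weak approximation, there is a rational function $f$ such that $f/f_0$ is a $q$-th power in the completed residue field at $\bar x$, and $f$ is a $q$-th power in that at $\bar x'$. Remove small open discs about the cusps and the zeros and poles of $f$. This gives a connected affinoid $U$ containing the image of $F_0$.

By Theorem C, $\kappa_q(f)|_U=s^*c'$ for a cover $\overline Y'\to\overline Y$. Choose the projection $\widehat X\to\overline Y'$ so that $x$ maps to $s(\bar x)$, and let $H'\subset H$ be the corresponding subgroup. The set $s(U)$ is open and closed in the preimage of $U$, so all of $F_0$ maps into it. Hence $H_x,H_{x'}\subset H'$.

Viewed as a character of $H'$, the class $c'$ equals $\chi$ on $H_x$ and vanishes on $H_{x'}$. Both groups contain $g$, a contradiction. ∎

For the rest of this section, let $X_1,X_2$ be good. Let $\alpha:\Pi_1\to\Pi_2$ be an isomorphism such that $\alpha$ and $\alpha^{-1}$ preserve elliptic subgroups. Covers $Y_1,Y_2$ *correspond* if their groups are $H$ and $\alpha(H)$. We write $\alpha_*:H^1(Y_1,\mathbb Z_p)\to H^1(Y_2,\mathbb Z_p)$ for the induced isomorphism.

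By Proposition 4.4, the nontrivial stabilizers are exactly the maximal elliptic subgroups, and each fixes a unique point. So the rule
$$\alpha(\Pi_{1,x})=\Pi_{2,h(x)}$$
defines an $\alpha$-equivariant bijection $h$ between the points with nontrivial stabilizer. It descends to bijections between their images in corresponding covers, compatibly with the covering maps.

**Lemma 4.5.** *For corresponding covers, $h$ induces a bijection $\mathbb H(Y_1)\to\mathbb H(Y_2)$. This bijection and its inverse map arcs homeomorphically onto arcs and preserve points of type 2. Moreover, $\alpha_*$ identifies $H^1(\overline Y_1,\mathbb Z_p)$ with $H^1(\overline Y_2,\mathbb Z_p)$.*

*Proof.* The graph of $h$ on $\widehat\Sigma(H,N)$ is the projection of the compact set
$$\{(g,x_1,x_2):g\in H\setminus N,\ gx_1=x_1,\ \alpha(g)x_2=x_2\}.$$
So $h$ induces a homeomorphism $\Sigma(H,N)\to\Sigma(\alpha H,\alpha N)$. By Lemma 4.3, both $h$ and $h^{-1}$ are defined and continuous on every skeleton. The first two assertions follow from (F1).

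The cusps are exactly the points outside $\mathbb H(Y_i)$ whose stabilizers are not pro-$p$. Hence $\alpha$ preserves cuspidal inertia groups, which gives the last assertion. ∎

**Proposition 4.6.** *There are closed discs $D_i\subset X_i$, an isomorphism $E\mapsto E'$ between their sets of closed subdiscs ordered by inclusion, and isomorphisms*
$$\Phi_E:H^1(E,\mathbb Z_p)\to H^1(E',\mathbb Z_p)$$
*compatible with restriction. They have the following property. For corresponding covers and any section $s_1:E\to Y_1$, there is a section $s_2:E'\to Y_2$ with*
$$\Phi_E(s_1^*c)=s_2^*(\alpha_*c)\qquad\text{for all }c\in H^1(Y_1,\mathbb Z_p).\tag{4.1}$$

*Proof.* Choose a point $x_1\in X_1$ of type 2 and put $x_2=h(x_1)$. Since $h$ preserves arcs, it matches the components of $\overline X_1\setminus\{x_1\}$ with those of $\overline X_2\setminus\{x_2\}$. All but finitely many of these are open discs without cusps. Choose a matching pair $B_1,B_2$ of such discs.

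A closed subdisc of $B_i$ is determined by its boundary point $b$, of type 2. It consists of the points whose arc to $x_i$ contains $b$. So $h$ matches the closed subdiscs $E\subset B_1$ and $E'\subset B_2$, with $h(E\cap\mathbb H(X_1))=E'\cap\mathbb H(X_2)$. Let $D_1,D_2$ be one matching pair.

Let $\widehat E$ be a compatible choice of a component over $E$ in every pointed cover of $X_1$. Its stabilizer $\Pi_{\widehat E}$ is the image of $\pi_1^{\rm alg}(E)\to\Pi_1$. The natural injection
$$\operatorname{Hom}_{\rm cont}(\Pi_{\widehat E},\mathbb Z/p^n)\to H^1(E,\mathbb Z/p^n)$$
is surjective by Corollary 3.5(1). The same therefore holds with coefficients $\mathbb Z_p$, and on $X_2$.

Components over $E$ are detected by arcs between points of type 2 or 3. So $h$ matches them with the components over $E'$, equivariantly and compatibly with inclusions. Thus $\alpha(\Pi_{\widehat E})=\Pi_{\widehat E'}$ for the matching system $\widehat E'$, and this defines $\Phi_E$. Any two choices of $\widehat E$ are conjugate, so $\Phi_E$ is independent of the choice. Choosing nested systems shows that it is compatible with restriction.

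Given $s_1$, choose $\widehat E$ over $s_1(E)$. Then $\Pi_{\widehat E}\subset H$, so $\Pi_{\widehat E'}\subset\alpha(H)$. The image of $\widehat E'$ in $Y_2$ therefore has degree one over $E'$. It defines $s_2$, and (4.1) holds by construction. ∎

## 5. Rigidity of the disc

Identify each $D_i$ with $\{|z|\le1\}$ over $C_i$. For a class $c$ on a subdisc, write $\omega_c=g_c\,dz$.

**Proposition 5.1.** *Suppose given an order isomorphism $E\mapsto E'$ between the closed subdiscs of $D_1$ and $D_2$, and group isomorphisms $\Phi_E:H^1(E,\mathbb Z_p)\to H^1(E',\mathbb Z_p)$ compatible with restriction. Then there are a bijection $h:D_1(C_1)\to D_2(C_2)$ carrying each $E(C_1)$ onto $E'(C_2)$, an isometric field isomorphism $\sigma:C_1\to C_2$, and a unit $A\in\mathcal O(D_2)$ such that*
$$g_{\Phi_Ec}(hy)=A(hy)\,\sigma\big(g_c(y)\big)\tag{5.1}$$
*for all $E$, all $c\in H^1(E,\mathbb Z_p)$ and all $y\in E(C_1)$.*

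*Proof.* Write $r(E)$ for the radius of $E$, and put
$$\nu_E(c)=\inf\{p^{-n}:n\ge0,\ c|_E\in p^nH^1(E,\mathbb Z_p)\}.$$
The maps $\Phi$ preserve $\nu$. Divisibility by $p^n$ is equivalent to triviality modulo $p^n$. So (F2) gives, on either side,
$$r(E)\|g_c\|_E\le\nu_E(c),\qquad\nu_E(\kappa(u))\le p^3\|u-1\|_E.\tag{5.2}$$
It also gives $\nu_E(c)\le p^3r(E)$ when $c$ is defined on the whole unit disc.

*Step 1. The map on points.* For $c=\kappa(1+pz)$ on $D_1$,
$$p^{-1}r(E)\le\nu_E(c)=\nu_{E'}(\Phi c)\le p^3r(E').$$
By symmetry, $p^{-4}\le r(E')/r(E)\le p^4$. Thus nested families of discs with radii tending to zero correspond. By completeness they define a bijection $h$ on points that carries $E(C_1)$ onto $E'(C_2)$. It satisfies
$$|hy-hy_0|\le p^4|y-y_0|.\tag{5.3}$$

*Step 2. The map on values.* Near $y$, write $c=\kappa(u)$ with $u(y)=1$. Then $u'(y)=g_c(y)$. As $E$ shrinks to $y$, (5.2) gives
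$$|g_c(y)|\le\liminf\frac{\nu_E(c)}{r(E)}\le\limsup\frac{\nu_E(c)}{r(E)}\le p^3|g_c(y)|.$$
Together with Step 1 this yields
$$p^{-7}|g_c(y)|\le|g_{\Phi c}(hy)|\le p^7|g_c(y)|.\tag{5.4}$$

Tensor the cohomology groups with $\mathbb Q$. Every polynomial $P$ is then $g_c$ for a class on the unit disc: take $c=p^{-n}\kappa(\exp(p^n\!\int_0^z\! P))$ with $n$ large. In particular, evaluation at a point is surjective on both sides. By (5.4), there is a unique additive bijection $\phi_y:C_1\to C_2$ such that
$$\phi_y(g_c(y))=g_{\Phi c}(hy)$$
for all classes $c$ defined near $y$. It satisfies $p^{-7}|a|\le|\phi_y(a)|\le p^7|a|$.

Consequently, for each polynomial $P\in C_1[z]$ there is $P^\dagger\in\mathcal O(D_2)$ with
$$P^\dagger(hy)=\phi_y(P(y))\qquad\text{for all }y.\tag{5.5}$$
For a constant $a$ we have $\|a^\dagger\|\le p^7|a|$. With (5.3) this gives
$$|\phi_y(a)-\phi_{y_0}(a)|\le p^{11}|a|\,|y-y_0|.\tag{5.6}$$

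*Step 3. Multiplicativity.* Fix $y_0$ and write $\phi=\phi_{y_0}$. For $a\in C_1$, put $P_a=a(z-y_0)$. The function $P_a^\dagger$ vanishes at $hy_0$. Let $\psi(a)$ be its derivative there.

For $v\in C_1$ and large $n$, put
$$y_n=y_0+p^nv,\qquad\delta_n(v)=p^{-n}(hy_n-hy_0).$$
The sequence $\delta_n(v)$ is bounded by (5.3). Taylor's formula and (5.5) give
$$\phi_{y_n}(av)=p^{-n}P_a^\dagger(hy_n)=\psi(a)\delta_n(v)+o(1).$$
By (5.6), it follows that $\psi(a)\delta_n(v)\to\phi(av)$.

Taking $a=v=1$ shows that $\psi(1)\ne0$. Taking $a=1$ then shows that $\delta_n(v)\to\phi(v)/\psi(1)$. Therefore
$$\phi(av)=\frac{\psi(a)}{\psi(1)}\,\phi(v).$$
Setting $v=1$ identifies $\psi(a)/\psi(1)$ with $\phi(a)/\phi(1)$. So $\sigma_{y_0}=\phi/\phi(1)$ is multiplicative, and hence a field isomorphism. Applying the bounds on $\phi$ to powers of $a$ shows that it is isometric.

*Step 4. Independence of the point.* The function $A=1^\dagger$ has no zeros, so it is a unit. The functions $S_a=a^\dagger/A$ satisfy $S_a(hy)=\sigma_y(a)$, so $S_{ab}=S_aS_b$.

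Since $C_1$ is algebraically closed, each $S_a$ with $a\ne0$ is a $p^n$-th power of a unit for every $n$. Thus $\|S_a'/S_a\|\le p^{-n}$ for every $n$, and $S_a$ is constant. So $\sigma_y=\sigma$ is independent of $y$, which proves (5.1). ∎

## 6. Recovering the curve

We first prove a statement about profinite groups.

**Theorem 6.1.** *Let $X_1,X_2$ be minimal hyperbolic curves. Let $\alpha:\pi_1^{\rm alg}(X_1)\to\pi_1^{\rm alg}(X_2)$ be an isomorphism such that $\alpha$ and $\alpha^{-1}$ preserve elliptic subgroups. Up to an inner automorphism, $\alpha$ is induced by a unique element of $\operatorname{Isom}(X_1,X_2)$.*

*Proof. Existence.* By Lemma 4.2, there is an open normal subgroup $N_0\subset\Pi_1$ such that $N_0$ and $\alpha(N_0)$ both define good covers. Apply Propositions 4.6 and 5.1 to these two covers. We obtain $D_1,D_2,h,A$ and $\sigma$.

Let $N\subset N_0$ be open and normal in $\Pi_1$, with corresponding covers $Y_1,Y_2$. Identify their Galois groups with $G=\Pi_1/N$ by means of $\alpha$. By Lemma 4.5, we can also identify the $G$-modules
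$$M=H^1(\overline Y_1,\mathbb Z_p)=H^1(\overline Y_2,\mathbb Z_p).$$

The curves $\overline Y_i$ are not hyperelliptic. By (F3), evaluation of the forms $\omega_c$ embeds $\overline Y_i$, $G$-equivariantly, in the projective space of lines in $\operatorname{Hom}_{\mathbb Z_p}(M,C_i)$. After base change of the first embedding by $\sigma$, we have two embeddings in the same projective space $\mathbb P$ over $C_2$:
$$j_1:\overline Y_1^{\,\sigma}\hookrightarrow\mathbb P,\qquad j_2:\overline Y_2\hookrightarrow\mathbb P .$$

Choose a closed disc $E\subset D_1$ small enough to admit a section $s_1:E\to Y_1$, and let $s_2$ be as in (4.1). For $y\in E(C_1)$, formulas (4.1) and (5.1) give
$$g_{s_2^*c}(hy)=A(hy)\,\sigma\big(g_{s_1^*c}(y)\big)\qquad\text{for all }c\in M.$$
This says that $j_1(s_1(y)^\sigma)=j_2(s_2(hy))$. The two irreducible image curves share infinitely many points, so they coincide. We obtain a $G$-equivariant isomorphism
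$$f_N=j_2^{-1}j_1:\overline Y_1^{\,\sigma}\to\overline Y_2.$$

For $N'\subset N$, the pullback $M\to M'$ defines a linear projection $\mathbb P'\dashrightarrow\mathbb P$. By functoriality in (F3), it induces the covering map on each side. So the $f_N$ are compatible.

Their quotients give a single isomorphism $f:\overline X_1^{\,\sigma}\to\overline X_2$. It matches the branch loci of the covers, which for small $N$ are the sets of cusps. Thus $(\sigma,f)\in\operatorname{Isom}(X_1,X_2)$. The $f_N$ form an $\alpha$-equivariant isomorphism of universal pro-covers over $f$. So $(\sigma,f)$ induces the outer class of $\alpha$.

*Uniqueness.* Suppose that $(\sigma,f)\in\operatorname{Isom}(X,X)$ induces an inner automorphism of $\Pi$. It then has a lift to the universal pro-cover that commutes with $\Pi$. This lift sends each point of $\widehat X$ to a point with the same stabilizer. By Lemma 4.3 and Proposition 4.4, applied to a good cover, it fixes every point of type 2.

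Let $\tau$ be the induced automorphism of the field $C(X)$. For $t\ne0$, the function $\tau(t)/t$ has absolute value $1$ at every point of type 2, so it is constant. For nonconstant $t$, write $\tau(t)=\lambda t$ and $\tau(t+1)=\mu(t+1)$ with $\lambda,\mu\in C$. Comparing gives $\lambda=\mu=1$. The nonconstant functions generate $C(X)$, so $\tau$ is the identity. ∎

*Proof of Theorem A.* Injectivity follows from the uniqueness in Theorem 6.1.

Let $\beta$ be an isomorphism of tempered groups. By Lemma 4.1, its profinite completion satisfies the hypothesis of Theorem 6.1. So $\beta$ differs from a geometric isomorphism by conjugation by some $\gamma\in\Pi_2$, and $\gamma$ normalizes $\pi_1^{\rm temp}(X_2)$. It remains to show that $\gamma\in\pi_1^{\rm temp}(X_2)$. We follow [A, 6.2.1].

Use (F4) for $X_2$. By Lemma 4.2 and Corollary 3.5(2), the free groups $F_n$ have rank at least $2$ for large $n$. Such a group is its own normalizer in its profinite completion [A, 3.2.1].

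The image $\gamma_n$ of $\gamma$ in $\widehat\Delta_n$ normalizes $\Delta_n$. After multiplication by an element of $\Delta_n$, it lies in $\widehat F_n$ and normalizes $\Delta_n\cap\widehat F_n=F_n$. Hence $\gamma_n\in\Delta_n$ for all large $n$, and $\gamma\in\varprojlim\Delta_n$. ∎

*Proof of Corollary B.* The group of isometric automorphisms of $\mathbb C_p$ is $G_{\mathbb Q_p}$, so part 1 follows from Theorem A.

The curve $T$ and its automorphism group $S_3$ are defined over $\mathbb Q$. Hence $\operatorname{Out}\pi_1^{\rm temp}(T)=G_{\mathbb Q_p}\times S_3$. This group injects into $\operatorname{Out}\pi_1^{\rm alg}(T)$ by Theorem 6.1. Its image is compact, hence closed. This proves part 2.

By [A, §§8.6–8.7], we have $G_{\mathbb Q_p}\subset GT_p\subset GT_p^{(4)}$, and $GT_p^{(4)}$ lies in the centralizer of $S_3$ in $\operatorname{Out}\pi_1^{\rm temp}(T)$. Since $S_3$ has trivial centre, that centralizer is $G_{\mathbb Q_p}$. Taking closures gives the statement for $\widehat{GT}_p$. ∎

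**Remark.** André's intersection theorem follows for every hyperbolic curve $X$ over a number field $k$, with $v$ the place given by $\bar k\subset\mathbb C_p$. By Corollary B(1), $G_{k_v}$ has finite index in $\operatorname{Out}\pi_1^{\rm temp}(X_{\mathbb C_p})$, which is therefore closed in $\operatorname{Out}\pi_1^{\rm alg}(X_{\bar k})$. The outer action of $G_k$ is faithful [HM1]. So the intersection with $G_k$ contains $G_{k_v}$ with finite index. It equals $G_{k_v}$, because decomposition groups of distinct places of $\bar k$ intersect trivially.
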